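\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\C}{\mathbb C}
\newcommand{\sfG}{\mathsf G}
\newcommand{\sfH}{\mathsf H}
\newcommand{\sfK}{\mathsf K}
\newcommand{\CS}{\mathcal S}
\newcommand{\CD}{\mathcal D}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Good symmetric pairs that are not Gelfand pairs]{Missing poles of Igusa zeta integrals and good symmetric pairs that are not Gelfand pairs}
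\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every $p$-adic field we disprove two conjectures of Aizenbud and Gourevitch: that every symmetric pair is regular, and that every good symmetric pair is a Gelfand--Kazhdan pair. We exhibit good pairs of every rank, with absolutely almost simple and simply connected groups, for which multiplicity one fails for unitary representations. The extra invariant functional comes from a character which is admissible on a boundary orbit, but at which the Igusa zeta integral has no pole. We also give a good pair for which multiplicity one fails for a supercuspidal representation.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$. We write $\sfG,\sfH$ for algebraic groups over $F$ and $G,H$ for their groups of $F$-points. A symmetric pair $(\sfG,\sfH,\theta)$ consists of a reductive group $\sfG$, an involution $\theta$ of $\sfG$, and its fixed subgroup $\sfH$. For a smooth complex representation $\pi$ of $G$ we put
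\[ m(\pi):=\dim\Hom_H(\pi,\C). \]
The pair is a \textbf{Gelfand pair} if $m(\pi)\le1$ for all irreducible $\pi$. The usual way to prove this goes through the anti-involution $\sigma(g)=\theta(g)^{-1}$. By the criterion of Gelfand and Kazhdan (see \cite{GK} and \cite[Section 8]{AG1}), if all $H\times H$-invariant distributions on $G$ are fixed by $\sigma$, then
\begin{equation}\label{GKineq}
m(\pi)\,m(\pi^\vee)\le 1\quad\text{for all irreducible }\pi ,
\end{equation}
where $\pi^\vee$ is the contragredient. A pair with this property of distributions is called a GK pair. In a GK pair every closed double coset $HgH$ is stable under $\sigma$, and pairs satisfying this last condition are called \textbf{good}.

Aizenbud and Gourevitch conjectured that the closed double cosets are the only obstruction. They introduced a condition on the tangent space of $G/H$, called regularity, and proved that a good pair is a GK pair once all its descendants are regular. In \cite[Section 7.5]{AG1} they stated the following two conjectures over local fields of characteristic zero.
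\begin{enumerate}
\item[(A)] Every good symmetric pair is a GK pair.
\item[(B)] Every symmetric pair is regular.
\end{enumerate}

Regularity was established for Galois pairs and many classical pairs in \cite{AG1,AG2}, and for nice pairs by Sayag and Aizenbud (see \cite{Ai}). Carmeli \cite{Ca}, who calls good pairs stable, used these results to classify the Gelfand pairs in several classical families. Over $\C$, after a reduction by Rubio \cite{Ru}, both conjectures were recently proved by Li, Xiao and Yu \cite{LXY}. To our knowledge they have remained open over $p$-adic fields. In this paper we show that both are false over every $p$-adic field, and that a good pair need not be a Gelfand pair, even if only unitary representations are considered.

To explain the counterexample, consider $F^\times$ acting on $F$, as in Tate's thesis \cite{Ta}. A character is called admissible on an orbit if the orbit carries a nonzero distribution transforming by it. Every character is admissible on the open orbit, and the trivial one is also admissible on $\{0\}$. Still there is only one invariant distribution up to a scalar. The reason is that the zeta integral has a pole at the trivial character, and this prevents the invariant measure on $F^\times$ from extending invariantly. Hong \cite{Ho}, building on the generalized semi-invariant distributions of Hong and Sun \cite{HS}, turned this into a general principle. In particular, under the hypotheses of \cite[Corollary 2.7]{Ho}, a semi-invariant measure on $\{f\ne0\}$ extends semi-invariantly exactly when its Igusa zeta integral has no pole.

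Our failure of multiplicity one can be described in terms of this principle. On a space with one open and one closed orbit, it says that uniqueness depends on a coincidence: every character admissible on both orbits has to be an actual pole. Goodness gives no reason for this coincidence. Let $E/F$ be a quadratic extension, and let $\SL_2(E)$ act on the flag variety of the non-split inner form of $\Sp_4$. Then two characters are admissible on the closed orbit. They differ by the quadratic character of $E/F$, and only one of them is a pole. The other gives a principal series with two invariant functionals, and we prove that both belong to the same irreducible constituent.

Some related phenomena are known. L.~Zhang \cite{Zh1} proved that $(\Sp_{4n}(F),\Sp_{2n}(E))$ is a Gelfand pair; our pairs are inner forms of his, with the same subgroup. Rader and Rallis \cite{RR} observed on rank one spaces that singular invariant distributions need not be controlled by the regular orbits. Higher multiplicities caused by the quadratic character of $E/F$ occur for the Galois pairs of $\SL_2$ \cite{AP,Lu}, but (A) and (B) are known for Galois pairs.

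In Section \ref{main} we recall the definitions, construct the pairs, and state the main result (Theorem \ref{Main}). It is proved in Section \ref{proof}. In Section \ref{closed} we deduce goodness from Kneser's vanishing theorem. In Section \ref{cone} we compute all semi-invariant distributions on an isotropic cone from the poles of a zeta integral (Proposition \ref{key}). In Sections \ref{constituent} and \ref{compact} we extract an irreducible unitary representation of multiplicity two. Section \ref{nilpotent} treats regularity, and Section \ref{final} passes to higher rank. In Section \ref{example} we give a good pair for the split group $\GSp_4$ for which multiplicity one fails for a supercuspidal representation (Theorem \ref{cusp}).

\section{Main theorem}\label{main}

For an $\ell$-space $X$ in the sense of \cite{BZ1}, let $\CS(X)$ be the space of locally constant compactly supported functions, and let $\CD(X)$ be its dual. The next two definitions are those of \cite[Section 7]{AG1}.

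\begin{definition}
A symmetric pair is \emph{good} if $\sigma(HgH)=HgH$ for every double coset which is closed in $G$. It is a \emph{GK pair} if every $H\times H$-invariant element of $\CD(G)$ is fixed by $\sigma$.
\end{definition}

Let $\fp$ be the $(-1)$-eigenspace of $\theta$ in the Lie algebra of $G$. Let $Q(\fp)$ be the $\sfH$-stable complement of the space of $\sfH$-fixed vectors in $\fp$. Let $\Gamma\subset Q(\fp)$ be the nilpotent cone, which consists of the vectors whose orbit has $0$ in its closure.

\begin{definition}\label{regular}
An element $w\in G$ is \emph{admissible} if
\begin{enumerate}
\item $\Ad(w)$ commutes with $\theta$;
\item $\Ad(H)|_\fp$ has index at most two in the group generated by it and $\Ad(w)|_\fp$;
\item $\Ad(w)$ preserves every closed $H$-orbit in $\fp$.
\end{enumerate}
The pair is \emph{regular} if the following holds for each admissible $w$: if $\Ad(w)$ fixes all $H$-invariant distributions on $Q(\fp)\setminus\Gamma$, then it fixes all $H$-invariant distributions on $Q(\fp)$.
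\end{definition}

Let $E=F(\iota)$ be any quadratic field extension, with $\iota^2=d\in F^\times$. Let $\eta$ be the quadratic character of $F^\times$ whose kernel is the group of norms from $E^\times$, and fix $c\in F^\times$ with $\eta(c)=-1$. Then
\[ D=E\oplus Ej,\qquad j^2=c,\qquad je=\bar e j\quad(e\in E) \]
is the quaternion division algebra over $F$. We write $a\mapsto\bar a$ for its main involution, $\tr(a)=a+\bar a$, and $\nu(a)=a\bar a$. The reduced norm $\nu\colon D^\times\to F^\times$ is surjective. For a matrix $g$ over $D$ we put $g^*={}^t\bar g$.

Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and let $J_n=\diag(J,\dots,J)$ with $n$ blocks. On the right $D$-module $D^{2n}$ of column vectors consider the hermitian form
\[ h(v,v')=v^*\,jJ_n\,v' . \]
Let $\sfG_n$ be its isometry group. It is a non-split inner form of $\Sp_{4n}$, so it is absolutely almost simple and simply connected. Left multiplication by $\iota$ is $D$-linear and has square $d$. It is self-adjoint for $h$, because $\bar\iota j=j\iota$. Therefore
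\[ \theta(g)=\iota g\iota^{-1} \]
is an involution of $\sfG_n$. A matrix commutes with $\iota$ exactly when its entries lie in $E$, and then $g^*jJ_ng=j\,{}^tgJ_ng$. Hence the fixed subgroup is $\sfH_n=\mathrm{Res}_{E/F}\Sp_{2n}$.

\begin{theorem}\label{Main}
Let $F$ be any finite extension of $\mathbb Q_p$, and let $E/F$ be any quadratic field extension.
\begin{enumerate}
\item For every $n\ge1$, the symmetric pair $(\sfG_n,\sfH_n,\theta)$ is good.
\item For every $n\ge1$, there is an irreducible unitary representation $\pi$ of $G_n$ with $m(\pi)\ge2$. For $n=1$ one can take $\pi$ to be a subrepresentation of $\CS(H_1\backslash G_1)$ with $m(\pi)=2$.
\item The symmetric pair $(\sfG_1,\sfH_1,\theta)$ is not regular.
\end{enumerate}
\end{theorem}

Here a unitary representation means a smooth representation with an invariant inner product.

\begin{corollary}
Conjectures {\rm(A)} and {\rm(B)} are false over every $p$-adic field. Moreover, no constant bounds the multiplicities of all good symmetric pairs over $F$.
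\end{corollary}

\begin{proof}
For $\pi$ irreducible and unitary, $\pi^\vee$ is the complex conjugate of $\pi$, so $m(\pi^\vee)=m(\pi)$. By part (2) and \eqref{GKineq}, none of the good pairs in part (1) is a GK pair. Part (3) contradicts (B). The product of $k$ copies of $(\sfG_1,\sfH_1,\theta)$ is good, and it has an irreducible representation of multiplicity at least $2^k$.
\end{proof}

\begin{remark}
\begin{enumerate}
\item If $c$ is taken to be a norm, the same formulas define the Gelfand pair $(\Sp_{4n}(F),\Sp_{2n}(E))$ of \cite{Zh1}. The difference between the two cases is visible in Lemma \ref{conj} and Proposition \ref{irregular}.
\item The group $\sfG_1$ is the spin group of a five-dimensional quadratic space of Witt index one. The corresponding pair $(\mathrm O_5,\mathrm O_4\times\mathrm O_1)$ is regular by \cite{AG2}. So regularity does not depend only on the Lie algebra and its involution.
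\item We make no claim about (A) or (B) over $\mathbb R$.
\end{enumerate}
\end{remark}

\section{Proof of the main theorem}\label{proof}

\subsection{Closed double cosets}\label{closed}

We begin over an algebraic closure $\bar F$.

\begin{lemma}\label{geom}
Let $W$ be a symplectic space over $\bar F$, let $\epsilon\in\Sp(W)$ satisfy $\epsilon^2=1$, and let $\sfK$ be the centralizer of $\epsilon$ in $\Sp(W)$. Suppose that $\sfK g\sfK$ is Zariski closed. Then it contains $\epsilon g^{-1}\epsilon$, and the stabilizer of $g$ in $\sfK\times\sfK$ is a product of symplectic groups.
\end{lemma}

\begin{proof}
By \cite[Theorem 7.5]{Ri}, a closed double coset meets a torus on which the involution acts by inversion. Both assertions depend only on the double coset. So we may assume that $g$ is semisimple and $\epsilon g^{-1}\epsilon=g$, which gives the first assertion.

The stabilizer of $g$ is isomorphic to $\sfK\cap g\sfK g^{-1}$, which is the centralizer of $x=g^2$ in $\sfK$. Let $W_t$ be the $t$-eigenspace of $x$, so that $\epsilon W_t=W_{1/t}$. For $t=\pm1$, the space $W_t$ is the orthogonal sum of two eigenspaces of $\epsilon$, and it contributes their symplectic groups. For $t\ne\pm1$, the spaces $W_t$ and $W_{1/t}$ are isotropic and dual to each other. An automorphism of $W_t\oplus W_{1/t}$ commuting with $x$ and $\epsilon$ is the same thing as an automorphism of $W_t$. It is symplectic if and only if it preserves the form $\langle u,\epsilon u'\rangle$ on $W_t$. This form is non-degenerate and alternating, so the contribution is again a symplectic group.
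\end{proof}

\begin{proposition}\label{good}
The pair $(\sfG_n,\sfH_n,\theta)$ is good.
\end{proposition}

\begin{proof}
Suppose that $H_ngH_n$ is closed in $G_n$. Then $\sfH_ng\sfH_n$ is Zariski closed. Otherwise, by \cite[Corollary 4.3]{Ke}, there is a cocharacter of $\sfH_n\times\sfH_n$ defined over $F$ along which $g$ has a limit outside $\sfH_ng\sfH_n$, and this limit lies in the closure of $H_ngH_n$.

Over $\bar F$ we are in the situation of Lemma \ref{geom}, with $\epsilon=\iota/\sqrt d$. So the $F$-variety
\[ \{(k,k')\in\sfH_n\times\sfH_n \mid kgk'^{-1}=\sigma(g)\} \]
is a torsor under a connected, semisimple, simply connected $F$-group. By Kneser's theorem \cite[Theorem 6.4]{PR}, such a torsor over a $p$-adic field has a rational point. Hence $\sigma(g)\in H_ngH_n$.
\end{proof}

\subsection{Semi-invariant distributions on the isotropic cone}\label{cone}

In Sections \ref{cone}--\ref{nilpotent} we take $n=1$, and we write $G=G_1$ and $H=H_1=\SL_2(E)$. Put
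\[ X=\{v\in D^2\setminus\{0\}\mid h(v,v)=0\}. \]
By Witt's theorem $G$ acts transitively on $X$.

Write $v\in D^2$ as $u+u'j$ with $u,u'\in E^2$. This identifies $D^2$ with the space of $2\times2$ matrices $(u,u')$ over $E$, on which $H$ acts by left multiplication. Put $\Delta(v)=\det(u,u')$. Since $h(u,u')=j\det(u,u')$, we find
\[ h(v,v)=c\tr\Delta(v),\qquad h(v,\iota v)=c\tr(\iota\Delta(v)). \]
Thus $X$ is the set of nonzero $v$ with $\Delta(v)\in F\iota$. Define $f\colon X\to F$ by $\Delta(v)=f(v)\iota$. Then
\begin{equation}\label{f}
h(v,\iota v)=2cd\,f(v),\qquad f(kva)=\nu(a)f(v)\quad(k\in H,\ a\in D^\times).
\end{equation}
The determinant is a submersion on nonzero $2\times2$ matrices. Hence $X$ is an $F$-analytic manifold and $f$ is a surjective submersion.

Let $r=(k,a)\in H\times D^\times$ act on $X$ by $r\cdot v=kv\bar a$, and on $\CS(X)$ by $(r\phi)(v)=\phi(r^{-1}\cdot v)$. For a character $\chi$ of $F^\times$, we call a distribution $\xi$ \emph{$\chi$-invariant} if
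\[ \xi(r\phi)=\chi(\nu(a))\,\xi(\phi)\quad\text{for all } r=(k,a)\text{ and all }\phi . \]
We write $\CD(Y)^\chi$ for the space of such distributions on a stable locally closed subset $Y\subset X$. Put $X_f=\{f\ne0\}$ and $X_0=\{f=0\}$. There is an exact sequence
\begin{equation}\label{exact}
0\to\CD(X_0)^\chi\to\CD(X)^\chi\to\CD(X_f)^\chi .
\end{equation}

Let $\mu$ be the Gelfand--Leray measure on $X$ obtained from a Haar measure on $D^2$ and the map $v\mapsto h(v,v)\in F$. It is $G$-invariant. Right multiplication by $a\in D^\times$ scales the Haar measure by $\abs{\nu(a)}^4$ and multiplies $h(v,v)$ by $\nu(a)$, so it scales $\mu$ by $\abs{\nu(a)}^3$. Hence
\[ \mu_\chi=\chi(f)\abs f^{-3}\mu \]
is a $\chi$-invariant measure on $X_f$.

\begin{lemma}\label{orbits}
\begin{enumerate}
\item For every $\chi$ we have $\CD(X_f)^\chi=\C\mu_\chi$.
\item The space $\CD(X_0)^\chi$ is one-dimensional if $\chi=\abs\cdot^2$ or $\chi=\eta\abs\cdot^2$, and it is zero otherwise.
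\item Every $H$-invariant distribution $\xi$ on $X_0$ satisfies $\xi((1,z)\phi)=\abs z^4\xi(\phi)$ for $z\in F^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $H$ is transitive on the matrices with a given nonzero determinant, and $\nu$ is surjective. So $X_f$ is a single orbit of $H\times D^\times$, which gives (1).

The set $X_0$ consists of the matrices of rank one, that is, of the vectors $ua$ with $u\in E^2\setminus\{0\}$ and $a\in D^\times$. It is a single orbit, and
\[ X_0\simeq(E^2\setminus\{0\})\times^{E^\times}D^\times . \]
Consequently $\CD(X_0)^\chi$ is the space of $H$-invariant functionals on the locally constant functions $\varphi$ on $E^2\setminus\{0\}$ with $\varphi(ut)=\chi(\nu(t))^{-1}\varphi(u)$ for $t\in E^\times$. These are the sections of a homogeneous line bundle on $\mathbb P^1(E)$. By Frobenius reciprocity, a nonzero invariant functional exists exactly when this is the bundle of densities, and it is then unique up to a scalar. The condition is that $\chi(\nu(t))=\abs{\nu(t)}^2$ for all $t\in E^\times$. This gives (2).

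A continuous section of $D^\times\to E^\times\backslash D^\times$ identifies $X_0$ with $(E^2\setminus\{0\})\times(E^\times\backslash D^\times)$, where $H\times F^\times$ acts on the first factor only. An $H$-invariant distribution is the tensor product of the Haar measure of $E^2$ with a distribution on the second factor. This gives (3).
\end{proof}

We now introduce the Igusa zeta integral
\[ Z_\chi(s,\phi)=\int_{X_f}\phi\,\abs f^s\,d\mu_\chi,\qquad\phi\in\CS(X). \]

\begin{lemma}\label{pole}
The integral $Z_\chi(s,\phi)$ converges for $\Re s\gg0$ and continues meromorphically. If $\chi\ne\abs\cdot^2$, it is holomorphic at $s=0$ for all $\phi$. If $\chi=\abs\cdot^2$, it has at most a simple pole at $s=0$, and the residue is a nonzero distribution.
\end{lemma}

\begin{proof}
Since $f$ is a submersion, the image of the measure $\phi\mu$ under $f$ is $\Phi(t)\,dt$ for some $\Phi\in\CS(F)$. We have $\Phi(0)>0$ if $\phi\ge0$ and $\phi|_{X_0}\ne0$. Moreover
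\[ Z_\chi(s,\phi)=\int_{F^\times}\Phi(t)\,\chi(t)\abs t^{s-2}\,\frac{dt}{\abs t}. \]
This is a Tate integral. It is holomorphic at $s=0$ unless $\chi\abs\cdot^{-2}$ is trivial. In that case the pole is at most simple, and the residue is a nonzero multiple of $\Phi(0)$.
\end{proof}

The character $\eta\abs\cdot^2$ appears in Lemma \ref{orbits}(2), but it does not give a pole. This has the following consequence.

\begin{proposition}\label{key}
We have
\[ \dim\CD(X)^\chi=\begin{cases}2&\text{if }\chi=\eta\abs\cdot^2,\\ 1&\text{otherwise.}\end{cases} \]
\end{proposition}

\begin{proof}
For $r=(k,a)$ we have
\begin{equation}\label{equiv}
Z_\chi(s,r\phi)=\chi(\nu(a))\abs{\nu(a)}^sZ_\chi(s,\phi).
\end{equation}
If $\chi\ne\abs\cdot^2$, then $Z_\chi(0,\cdot)$ is a $\chi$-invariant extension of $\mu_\chi$. The last map in \eqref{exact} is therefore surjective, and Lemma \ref{orbits} gives the dimension.

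Let $\chi=\abs\cdot^2$. We must show that $\mu_\chi$ has no $\chi$-invariant extension, and we follow the argument of \cite{Ho}. Write $Z_\chi(s,\cdot)=Z_{-1}s^{-1}+Z_0+\cdots$. Choose $z\in F^\times$ with $\abs z\ne1$, and define an operator $T$ on $\CD(X)$ by
\[ (T\xi)(\phi)=\xi((1,z)\phi)-\abs z^4\xi(\phi). \]
By \eqref{equiv} and Lemma \ref{pole},
\[ TZ_0=\abs z^4\log\abs{z^2}\cdot Z_{-1}\ne0 . \]
Suppose that $\xi$ is a $\chi$-invariant extension of $\mu_\chi$. Then $T\xi=0$. The distribution $Z_0-\xi$ is $H$-invariant and supported on $X_0$, so $T(Z_0-\xi)=0$ by Lemma \ref{orbits}(3). This is a contradiction.
\end{proof}

\subsection{The distinguished constituent}\label{constituent}

Let $e_1,e_2$ be the standard basis of $D^2$. The group $G$ has $F$-rank one, and the stabilizer $P=MN$ of the line $e_1D$ is a minimal parabolic subgroup. Its factors consist of the elements
\[ t(a)=\begin{pmatrix}a&0\\0&j^{-1}\bar a^{-1}j\end{pmatrix}\quad(a\in D^\times),\qquad
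n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix}\quad(b\in E\oplus F\iota j). \]
The modulus character of $P$ is $t(a)\mapsto\abs{\nu(a)}^3$. We have $N\cap H=\{n(b)\mid b\in E\}$, so $N/(N\cap H)\simeq F$. Put
\begin{equation}\label{w}
w=t(j)=\diag(j,-j^{-1}).
\end{equation}

\begin{lemma}\label{conj}
All nontrivial characters of $N$ which are trivial on $N\cap H$ are conjugate under $M$.
\end{lemma}

\begin{proof}
For $a\in E^\times$, conjugation by $t(a)$ sends $n(b)$ to $n(aba)$. It preserves $E$ and multiplies $\iota j$ by $\nu(a)$. Conjugation by $w$ sends $n(b)$ to $n(-jbj)$. It preserves $E$ and multiplies $\iota j$ by $c$. Since $\eta(c)=-1$, the element $c$ and the norms from $E^\times$ generate $F^\times$.
\end{proof}

Fix one such character $\psi$. For a smooth representation $\tau$ of $G$, let $\tau_N$ and $\tau_{N,\psi}$ be its unnormalized Jacquet module and its twisted Jacquet module. Both functors are exact.

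\begin{lemma}\label{nongeneric}
If $\tau_{N,\psi}=0$, then every $H$-invariant functional on $\tau$ is $G$-invariant.
\end{lemma}

\begin{proof}
The space $\tau_{N\cap H}$ is a smooth representation of $N/(N\cap H)\simeq F$. By Lemma \ref{conj}, its twisted coinvariants vanish for every nontrivial character of $F$. So $F$ acts on it trivially, and an $H$-invariant functional on $\tau$ is $N$-invariant. The element $J\in H$ conjugates $N$ to the opposite unipotent subgroup. These two unipotent subgroups generate $G$, because $\sfG_1$ is almost simple, simply connected and isotropic \cite[Theorem 7.6]{PR}.
\end{proof}

Let $I(\chi)$ be the representation of $G$ on the locally constant functions $\varphi$ on $X$ with
\[ \varphi(va)=\chi(\nu(a))^{-1}\varphi(v)\qquad(a\in D^\times). \]
It is the unnormalized induction of $\chi\circ\nu$ from $P$, and $I(\chi)^\vee\simeq I(\chi^{-1}\abs\cdot^3)$. The map which sends $\phi\in\CS(X)$ to the function $v\mapsto\int_{D^\times}\phi(va)\chi(\nu(a))\,d^\times a$ identifies $I(\chi)$ with the $(D^\times,\chi\circ\nu)$-coinvariants of $\CS(X)$. Therefore
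\[ \Hom_H(I(\chi),\C)=\CD(X)^\chi . \]
Put $I=I(\eta\abs\cdot^2)$, so that $I^\vee\simeq I(\eta\abs\cdot)$. Proposition \ref{key} gives
\begin{equation}\label{twoone}
m(I)=2,\qquad m(I^\vee)=1 .
\end{equation}

\begin{proposition}\label{pi}
The representation $I$ has length two. One of its irreducible constituents $\pi$ satisfies $m(\pi)\ge2$ and $\dim\pi_N=1$.
\end{proposition}

\begin{proof}
The Bruhat decomposition gives an exact sequence of $N$-modules
\[ 0\to\CS(N)\to I\to\C\to0 . \]
Hence $\dim I_{N,\psi}=1$ and $\dim I_N=2$. The characters of $M$ in $I_N$ are $(\eta\abs\cdot^2)\circ\nu$ and $(\eta\abs\cdot)\circ\nu$. They differ on the center of $M$, so $I_N$ is their direct sum. Every irreducible subquotient of a principal series has a nonzero Jacquet module \cite[Section 2]{BZ2}, so $I$ has length at most two.

By Frobenius reciprocity, the second character gives a nonzero map $I\to I^\vee$. If $I$ were irreducible, this would be an isomorphism, contrary to \eqref{twoone}. Thus $I$ has two constituents, each with a one-dimensional Jacquet module.

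Call them $\pi$ and $\tau$, where $\tau_{N,\psi}=0$. The representation $\tau$ is not trivial, since the trivial character does not occur in $I_N$. By Lemma \ref{nongeneric}, $m(\tau)=0$. Therefore $2=m(I)\le m(\pi)+m(\tau)=m(\pi)$.
\end{proof}

\subsection{Compactly supported coefficients}\label{compact}

Since $m(\pi)>\dim\pi_N$, some invariant functional on $\pi$ has vanishing asymptotics. This is an application of the theory of constant terms of Kato and Takano \cite{KT} and Lagier \cite{La}. We include the argument, which is short in rank one.

Let $\varpi$ be a uniformizer of $F$. For $v\in X_f$, the isotropic lines $vD$ and $\iota vD$ span $D^2$, by \eqref{f}. Let $a_v\in G$ be the element with
\[ a_v(v)=v\varpi,\qquad a_v(\iota v)=\iota v\varpi^{-1}. \]
Fix $v\in X_f$ and put $a=a_v$.

\begin{lemma}\label{polar}
There is a compact subset $\Omega\subset G$ with $G=\bigcup_{i\ge0}Ha^i\Omega$.
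\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{BO}, $G=HA\Omega_0$ for a compact set $\Omega_0$. Here $A$ is the union of representatives of the $H$-conjugacy classes of tori which are maximal among the $F$-split tori inverted by $\theta$. In our case such a torus has two isotropic eigenlines, and $\iota$ exchanges them. So it is generated by a compact group and an element $a_{v'}$ with $v'\in X_f$. The element $a_{v'}$ depends only on the line $v'D$, and $a_{v'}^{-1}=a_{\iota v'}$. Since $H$ is transitive on $X_f/D^\times$, all the elements $a_{v'}^{\pm1}$ are conjugate to $a$ under $H$. The lemma follows.
\end{proof}

\begin{proposition}\label{unitary}
The representation $\pi$ of Proposition \ref{pi} embeds in $\CS(H\backslash G)$. It is unitary, it is a quotient of $I$, and $m(\pi)=2$.
\end{proposition}

\begin{proof}
Let $N_v$ be the unipotent radical of the stabilizer of $vD$, and let $P^-$ be the stabilizer of $\iota vD$. Conjugation by $a$ contracts $N_v$. Conjugation by $a^{-1}$ contracts the unipotent radical of $P^-$ and fixes a Levi subgroup of $P^-$ pointwise. The double coset $HP^-$ is open, since $X_f/D^\times$ is an open $H$-orbit.

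Let $\ell\in\Hom_H(\pi,\C)$, $x\in\pi$ and $u\in N_v$. As $i\to\infty$ we have $a^iua^{-i}\to1$. So for large $i$ we can write $a^iua^{-i}=k_ip_i$, with $k_i\in H$, $p_i\in P^-$ and $p_i\to1$. Then also $a^{-i}p_ia^i\to1$, and
\[ \ell(a^iux)=\ell(p_ia^ix)=\ell\bigl(a^i(a^{-i}p_ia^i)x\bigr)=\ell(a^ix)\qquad\text{for } i\gg0 . \]
Thus the germ at infinity of the sequence $\ell(a^ix)$ depends only on the image of $x$ in $\pi_{N_v}$.

The space $\pi_{N_v}$ is one-dimensional, and $a$ acts on it by a scalar $\alpha\ne0$. Choose $x_0\in\pi$ with nonzero image in it. Then
\[ \ell(a^ix_0)=C(\ell)\,\alpha^i\qquad\text{for } i\gg0, \]
where $C$ is a linear form on $\Hom_H(\pi,\C)$. Since $m(\pi)\ge2$, there is $\ell\ne0$ with $C(\ell)=0$. For this $\ell$ and each $x\in\pi$, we have $\ell(a^ix)=0$ for large $i$. The set $\Omega x$ is finite, so by Lemma \ref{polar} the function $g\mapsto\ell(gx)$ has compact support on $H\backslash G$. This embeds $\pi$ in $\CS(H\backslash G)$. The space $H\backslash G$ has an invariant measure, so $\pi$ is unitary.

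In particular $m(\pi^\vee)=m(\pi)\ge2$. If $\pi$ were a subrepresentation of $I$, then $\pi^\vee$ would be a quotient of $I^\vee$, contrary to \eqref{twoone}. So $\pi$ is a quotient of $I$, and $m(\pi)\le m(I)=2$.
\end{proof}

\subsection{The nilpotent cone}\label{nilpotent}

\begin{proposition}\label{irregular}
The element $w$ of \eqref{w} is admissible, and it violates the condition in Definition \ref{regular}.
\end{proposition}

\begin{proof}
The space $\fp$ consists of the matrices $A$ with entries in $Ej$ such that $(jJA)^*=-jJA$. Writing $jJA=\iota y$, we identify $\fp$ with the space of hermitian $2\times2$ matrices $y$ over $E$. For $g\in G$ we have $jJg^{-1}Ag=g^*(jJA)g$. Also $w=j\beta$ with $\beta=\diag(1,-c^{-1})$. Hence
\begin{equation}\label{action}
\Ad(k^{-1})y=k^*yk\quad(k\in H),\qquad \Ad(w^{-1})y=c\,\beta\bar y\beta ,
\end{equation}
where $\bar y$ is the entrywise conjugate. Both operations preserve $\det y$.

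We have $Q(\fp)=\fp$. A matrix of rank one has the form $t\,u^*u$, with $t\in F^\times$ and $u$ a nonzero row vector, and $0$ lies in the closure of its orbit. So $\Gamma=\{\det y=0\}$.

For $t\ne0$, the set $\{\det y=t\}$ is a single $H$-orbit. Indeed, non-degenerate hermitian forms over a $p$-adic field are classified by dimension and discriminant. So two matrices $y,y'$ in this set satisfy $y'=g^*yg$ for some $g\in\mathrm{GL}_2(E)$, and $\det g$ has norm one. The determinant maps the unitary group of $y$ onto the elements of norm one, so we may take $\det g=1$. The closed orbits are therefore $\{0\}$ and these level sets, and $\Ad(w)$ preserves each of them. Since $\theta(w)=-w$, the automorphism $\Ad(w)$ commutes with $\theta$, the element $w$ normalizes $H$, and $w^2\in H$. Hence $w$ is admissible.

On each orbit in $\fp\setminus\Gamma$, the $H$-invariant distributions are the multiples of a positive measure. This measure is fixed by $w$, because $w^2\in H$. So no such orbit carries a nonzero distribution transforming by the sign character of $(H\cup wH)/H$. By the localization principle \cite[Theorem 6.9]{BZ1}, neither does $\fp\setminus\Gamma$. That is, $\Ad(w)$ fixes all $H$-invariant distributions on $\fp\setminus\Gamma$.

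On the other hand, the map $u\mapsto u^*u$ from row vectors to $\fp$ is proper, so
\[ \xi(\phi)=\int_{E^2}\phi(u^*u)\,du \]
is an $H$-invariant distribution on $\fp$. Its support is $\Gamma^+=\{u^*u\mid u\in E^2\}$. By \eqref{action}, $\Ad(w^{-1})\Gamma^+=c\,\Gamma^+$. The diagonal entries of matrices in $\Gamma^+$ are norms and $c$ is not, so $\Gamma^+\cap c\,\Gamma^+=\{0\}$. Thus $\Ad(w)$ does not fix $\xi$.
\end{proof}

\subsection{Final proof}\label{final}

Parts (1) and (3) of Theorem \ref{Main} are Propositions \ref{good} and \ref{irregular}. Part (2) for $n=1$ is Proposition \ref{unitary}. For $n\ge2$ we use two known facts. Let $Q$ be a parabolic subgroup of $G_n$ with Levi subgroup $L$, and let $\delta$ be an irreducible representation of $L$. Let $\Psi$ be the complex torus of unramified characters of $L$, and let $i_Q$ denote normalized induction.
\begin{enumerate}
\item[(a)] The representation $i_Q(\delta\otimes\kappa)$ is irreducible for $\kappa$ in a nonempty Zariski open subset of $\Psi$ \cite[Th\'eor\`eme 3.2]{Sa}.
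\item[(b)] Suppose that $\theta(Q)$ is opposite to $Q$, that $L=Q\cap\theta(Q)$, and that $\theta$ acts on $\Psi$ by inversion. Let $\ell\in\Hom_{L\cap H_n}(\delta,\C)$. On the sections of $i_Q(\delta\otimes\kappa)$ supported in the open set $QH_n$, consider the functional
\[ \varphi\mapsto\int_{(L\cap H_n)\backslash H_n}\ell(\varphi(k))\,dk . \]
For $\kappa$ in a nonempty Zariski open subset of $\Psi$, it extends to an $H_n$-invariant functional on $i_Q(\delta\otimes\kappa)$ \cite[Th\'eor\`eme 2.8]{BD}.
\end{enumerate}

The hermitian space $D^{2n}$ is the orthogonal sum of $n$ copies of $D^2$, each stable under $\iota$. For $1\le i\le n-1$, choose a vector $v_i\in X_f$ in the $i$-th copy. Let $Q$ be the stabilizer of the isotropic flag
\[ v_1D\subset v_1D+v_2D\subset\cdots\subset v_1D+\cdots+v_{n-1}D . \]
Then $\theta(Q)$ stabilizes the corresponding flag of the vectors $\iota v_i$, so it is opposite to $Q$ by \eqref{f}. We have
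\[ L=Q\cap\theta(Q)\simeq(D^\times)^{n-1}\times G_1 . \]
An element $b$ of the $i$-th factor acts by $v_i\mapsto v_ib$ and $\iota v_i\mapsto\iota v_i\bar b^{-1}$. Hence $\theta$ acts on this factor by $b\mapsto\bar b^{-1}$, and
\[ L\cap H_n=(\ker\nu)^{n-1}\times H_1 . \]
The unramified characters of $L$ are the products $\prod_i\abs{\nu(b_i)}^{s_i}$, and $\theta$ inverts them.

Let $\delta$ be trivial on $(D^\times)^{n-1}$ and equal to the representation $\pi$ of Proposition \ref{unitary} on $G_1$. It has two linearly independent $(L\cap H_n)$-invariant functionals. The unitary characters are Zariski dense in $\Psi$. So we can choose a unitary $\kappa$ for which (a) holds and (b) holds for both functionals. Then $i_Q(\delta\otimes\kappa)$ is irreducible and unitary. The two $H_n$-invariant functionals on it are linearly independent, as they are already independent on the sections supported in $QH_n$. This completes the proof of Theorem \ref{Main}. \qed

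\section{A supercuspidal example}\label{example}

In this section we show that (A) also fails for a split group, and that supercuspidality does not restore multiplicity one. We take $E/F$ unramified, so that $\eta(-1)=1$.

Give $W=E^2$ the $F$-bilinear symplectic form $\tr\det(u,u')$. Let $\sfG'=\GSp(W)\simeq\GSp_4$, with similitude character $\lambda$. Multiplication by $\iota$ is self-adjoint, and
\[ \theta'(g)=\lambda(g)^{-1}\iota g\iota^{-1} \]
is an involution of $\sfG'$. Let $\sfH'$ be its fixed subgroup. Since $\lambda\circ\theta'=\lambda^{-1}$, we have $\lambda=\pm1$ on $\sfH'$. It follows that $\sfH'^0=\mathrm{Res}_{E/F}\SL_2$ and
\[ H'=\SL_2(E)\sqcup w'\SL_2(E),\qquad w'(u_1,u_2)=(\bar u_1,-\bar u_2). \]

\begin{theorem}\label{cusp}
The symmetric pair $(\sfG',\sfH',\theta')$ is good, and $G'$ has an irreducible supercuspidal representation $\Pi$ with $\dim\Hom_{H'}(\Pi,\C)\ge2$.
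\end{theorem}

Supercuspidal multiplicity one for pairs whose generic double cosets are symmetric was studied by Hakim \cite{Ha}. The theorem shows that this symmetry alone is not sufficient.

We use the representation $\theta_{10}$ of Howe and Piatetski-Shapiro \cite{HPS}. Let $V$ be the field $E$ with its norm form, so that $\mathrm O(V)$ is compact. Realize the Weil representation of $\mathrm O(V)\times\Sp(W)$ in the Schr\"odinger model attached to the polarization $W=Ee_1\oplus Ee_2$. Its space is $\CS(V\otimes_FE)\simeq\CS(V^2)$, on which $\mathrm O(V)$ acts linearly. Let $\pi_0$ be the subspace on which $\mathrm O(V)$ acts by $\det$.

The character $\det$ occurs in $\CS(V^2)$. It does not occur in $\CS(V)$, since every vector is fixed by a reflection. So $\pi_0$ is the first occurrence of a cuspidal representation, and it is irreducible and supercuspidal by \cite[Chapitre 3, IV.4]{MVW}. For the distinction of $\theta_{10}$, see also \cite{Zh2}.

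\begin{lemma}\label{theta}
\begin{enumerate}
\item We have $\Hom_{\SL_2(E)}(\pi_0,\C)\ne0$.
\item If $g\in G'$ and $\eta(\lambda(g))=-1$, then the conjugate of $\pi_0$ by $g$ is not isomorphic to $\pi_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quadratic space $V\otimes_FE$ over $E$ has two isotropic lines $\Lambda_1,\Lambda_2$. Each $\Lambda_i\otimes_EW$ is a Lagrangian subspace of $V\otimes_FW$ which is stable under $\SL_2(E)$. Up to a scalar, there is a unique functional on the Heisenberg representation which is fixed by this Lagrangian, namely the integral $\ell_i$ over $\Lambda_i$. So $\SL_2(E)$ acts on $\ell_i$ by a character. This character is trivial, because $\SL_2(E)$ is perfect.

The compact group $\mathrm{SO}(V)$ preserves each $\Lambda_i$ and its Haar measure, while reflections exchange the two lines. Normalize the measures so that reflections exchange $\ell_1$ and $\ell_2$. Then $\ell_1-\ell_2$ is nonzero and transforms by $\det$, so its restriction to $\pi_0$ is nonzero. This proves (1).

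The characters of the unipotent radical of the Siegel parabolic subgroup correspond to binary quadratic forms $q$. This group acts on $\CS(V^2)$ through the Gram matrix. For non-degenerate $q$, the twisted Jacquet module of $\CS(V^2)$ is therefore the space of functions on the set of pairs of vectors with Gram form $q$. This set is a torsor under $\mathrm O(V)$ if $q\simeq V$, and it is empty otherwise. So the non-degenerate forms occurring in $\pi_0$ are exactly those isometric to $V$. Modulo $\Sp(W)$ we may take $g=\diag(1,t)$ with $t=\lambda(g)$, and conjugation by $g$ scales $q$ by $t^{\pm1}$. The form $tV$ is isometric to $V$ only if $\eta(t)=1$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{cusp}]
Suppose that $H'gH'$ is closed. As in Proposition \ref{good}, $\sfH'g\sfH'$ is Zariski closed, and hence so is $\sfH'^0g\sfH'^0$. Over $\bar F$ write $g=zg_1$, with $z$ a scalar and $g_1$ symplectic. With $\epsilon=\iota/\sqrt d$ we have
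\[ \theta'(g)^{-1}=z\,\epsilon g_1^{-1}\epsilon . \]
By Lemma \ref{geom}, this element lies in $\sfH'^0g\sfH'^0$, and the stabilizer of $g$ in $\sfH'^0\times\sfH'^0$ is connected, semisimple and simply connected. Kneser's theorem gives $\theta'(g)^{-1}\in H'gH'$. So the pair is good.

The subgroup $F^\times\Sp(W)$ is open and normal of finite index in $G'$. By Clifford theory there is an irreducible representation $\Pi$ of $G'$ whose restriction to $\Sp(W)$ is a finite direct sum of conjugates of $\pi_0$. It is supercuspidal. Let $\Pi^\pm$ be the sum of the $\Sp(W)$-subrepresentations isomorphic to a conjugate of $\pi_0$ by some $g$ with $\eta(\lambda(g))=\pm1$. By Lemma \ref{theta}(2),
\[ \Pi=\Pi^+\oplus\Pi^- . \]
Both summands are stable under $H'$, since $\eta(-1)=1$.

By Lemma \ref{theta}(1), the space $\Hom_{\SL_2(E)}(\Pi^+,\C)$ is nonzero. The element $w'$ acts on it as an involution, and $\lambda(w')=-1$. After twisting $\Pi$ by $\chi\circ\lambda$, for a character $\chi$ of $F^\times$ with the appropriate value at $-1$, we obtain a nonzero $H'$-invariant functional $\ell$ on $\Pi^+$. Extend it by zero on $\Pi^-$.

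The element $g_0=\diag(1,c)$ satisfies $\theta'(g_0)=c^{-1}g_0$, so it normalizes $H'$. It exchanges $\Pi^+$ and $\Pi^-$, because $\lambda(g_0)=c$. Hence $\ell\circ\Pi(g_0)$ is a nonzero $H'$-invariant functional which vanishes on $\Pi^+$. It is linearly independent of $\ell$.
\end{proof}

\end{document}
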